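# Instanton homology and splicing knot complements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a splicing formula for framed instanton homology. It computes $I^\#$ of any three-manifold cut along a separating torus from three instanton knot homology groups of each side and two exact triangles joining them. The formula gives immersed curve invariants in instanton theory. As an application we prove the conjecture of Baldwin and Sivek that $\dim I^\#(Y)\ge5$ for every toroidal rational homology sphere $Y$, and we show that this bound is sharp.

## 1. Introduction

A basic question about any Floer homology is which homology spheres it fails to distinguish from $S^3$. For toroidal manifolds the natural tool is a gluing formula. In Heegaard Floer theory over $\mathbb F_2$, Eftekhary [Ef1] expressed $\widehat{HF}$ of a splice through three knot Floer groups of each knot and two exact triangles joining them. Bordered Floer homology [LOT] then led to the non-triviality theorems of [HL, Ef2], and to the immersed curves of Hanselman, Rasmussen and Watson [HRW]. The latter authors proved that $\dim\widehat{HF}\geq5$ in the presence of an essential separating torus. Instanton homology, which is tied directly to the fundamental group, has had no such formula. This paper supplies one, with complex coefficients and no hypothesis on the two pieces.

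Fix an oriented torus $T$ with three slopes $s_0,s_1,s_2$ at pairwise distance one. A *marked manifold* is a compact connected oriented three-manifold $M$ with an orientation-preserving identification $\partial M=T$. For a slope $s$, let $KHI(M,s)$ be the instanton knot homology [KM1] of the core of the filling $M(s)$. Put $\mathbb H_i(M)=KHI(M,s_i)$.

Every closed oriented three-manifold with a separating torus is $-M\cup_TM'$ for two marked manifolds. For the splice of $K_1$ and $K_2$, one may take the slopes $\infty,1,0$ of $K_1$, which are the slopes $0,1,\infty$ of $K_2$.

A *pair of triangles* $E$ consists of finite-dimensional vector spaces $E_i$, $i\in\mathbb Z/3$, and maps $f_i,\bar f_i\colon E_i\to E_{i+1}$, such that the $f_i$ form an exact triangle and so do the $\bar f_i$. Let $\operatorname{Hom}_\triangle(E,E')$ be the space of triples $\varphi_i\colon E_i\to E_i'$ commuting with all six maps.

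**Theorem 1.1.** *For every marked manifold $M$, the spaces $\mathbb H_i(M)$ carry a pair of triangles $\mathbb H(M)$, constructed from $M$ alone, such that for all $M,M'$ there is an exact sequence*
$$0\to \operatorname{Hom}_\triangle(\mathbb H(M'),\mathbb H(M))^*\to I^\#(-M\cup_TM')\to \operatorname{Hom}_\triangle(\mathbb H(M),\mathbb H(M'))\to0 .$$

If $h_i$ and $h_i'$ are the dimensions of $\mathbb H_i(M)$ and $\mathbb H_i(M')$, the dimensions of the outer terms differ by
$$\big|(h_0-h_1)(h_2'-h_1')-(h_2-h_1)(h_0'-h_1')\big|.\tag{1}$$
This is the expression in the rank bound of [Ef1].

Let $T^\circ$ be $T$ with one puncture, and let $a_s$ be the straight arc of slope $s$ from the puncture to itself. A *multicurve* is a finite collection, with multiplicities, of homotopy classes of primitive closed curves in $T^\circ$. Write $i(\cdot,\cdot)$ for the geometric intersection number.

**Theorem 1.2.** *The pair $\mathbb H(M)$ determines a multicurve $\gamma(M)$ in the punctured boundary of $M$, which is independent of the marking. It has no peripheral component and is preserved by the elliptic involution. For every slope $s$ we have $\dim KHI(M,s)=i(\gamma(M),a_s)$. Moreover*
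$$\dim I^\#(-M\cup_TM')\ge i(\gamma(M),\gamma(M')),$$
*with equality when the multicurves have no common component.*

The main application is [BS1, Conjecture 1.4].

**Theorem 1.3.** *If a rational homology sphere $Y$ contains an incompressible torus, then $\dim I^\#(Y)\ge5$. Equality holds for some toroidal integer homology sphere.*

**Corollary 1.4.** *Every toroidal integer homology sphere has non-zero reduced instanton homology $\widehat I$. Every toroidal rational homology sphere $Y$ with $|H_1(Y)|<5$ has an irreducible representation $\pi_1(Y)\to SU(2)$.*

The first statement follows from Theorem 1.3 and [Sc, Theorem 1.3]. The second is [BS1, Conjecture 1.5], which is deduced there from their Conjecture 1.4.

Baldwin and Sivek [BS1] proved the bound of Theorem 1.3 for splices of knots in homology spheres that are instanton L-spaces. Li and Ye [LY2] computed $I^\#$ for splices of knots in $S^3$ with twist knots. The representations in Corollary 1.4 were known for integer homology spheres [LPZ], and the $SL(2,\mathbb C)$ statement for $|H_1|<5$ is in [GSZ].

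The proof adds a handle to the gluing torus. Three Dehn twists of the resulting genus two surface exchange its handles, and regluing by them kills instanton homology. The three corresponding surgery triangles then resolve $I^\#$ into knot homology groups.

Several ingredients are borrowed. The three twists are those of Matsumoto's relation [Ma], and the algebra of twists is Seidel's [Se]. Categories of three-manifolds built from families of metrics, and their generation by surgery triads, go back to ideas of Donaldson and Fukaya and to unpublished work of Baldwin and Bloom on monopoles; see also [Cu, Ni, TY]. The algebra found in Section 4 is the one that Burban and Drozd [BD] attach to the nodal cubic, as Smith's work [Sm] would lead one to expect. The sum of two Hom spaces is familiar from the $E$-invariant of [DWZ].

**Remark 1.5.** We do not identify $f_i,\bar f_i$ with the contact bypass maps, nor $\gamma(M)$ with the curve of [HRW] in general. The latter would be a case of the conjectured isomorphism between the two theories [KM1]. Section 6 verifies it for the trefoils.

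## 2. The linear algebra of two triangles

Throughout, $\hom$ denotes a morphism complex, and $\operatorname{Hom}$ denotes its homology summed over all degrees. The *twist* of an object $X$ along $L$ is
$$\mathcal T_LX=\operatorname{Cone}(\operatorname{Hom}(L,X)\otimes L\to X).$$

### 2.1. Two differentials on one space

Consider finite-dimensional $\mathbb Z/2$-graded spaces $E=E_0\oplus E_1\oplus E_2$. A map $E\to E'$ is *triangular* if it sends each $E_i$ into $\bigoplus_{j\ge i}E'_j$.

We define a dg category $\mathcal B$. An object is such a space with two triangular differentials $D,\bar D$ having the same diagonal part. A morphism is a pair of triangular maps $(\varphi,\bar\varphi)$ having the same diagonal part. Its differential is the pair of graded commutators with $D$ and $\bar D$. This category has cones.

After cancellation we may assume that the diagonal part of $D$ vanishes. Its components are then $f_0\colon E_0\to E_1$, $f_1\colon E_1\to E_2$ and $\theta\colon E_0\to E_2$. Call $E$ *exact* if both differentials are acyclic. In this case $\ker f_1=\operatorname{im}f_0$, and $\theta$ induces an isomorphism $\ker f_0\to\operatorname{coker}f_1$. Its inverse defines $f_2\colon E_2\to E_0$. Doing the same for $\bar D$ gives a pair of triangles.

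Conjugating $D$ by a triangular map with identity diagonal changes $\theta$ by an arbitrary term $f_1k+k'f_0$. So $\theta$ may be made zero on a chosen complement of $\ker f_0$, with values in a chosen complement of $\operatorname{im}f_1$. In particular, an exact object is determined by its graded pair of triangles.

**Proposition 2.1.** *For exact objects $E,E'$ there is an exact sequence*
$$0\to\operatorname{Hom}_\triangle(E',E)^*\to\operatorname{Hom}_{\mathcal B}(E,E')\to\operatorname{Hom}_\triangle(E,E')\to0 .$$

*Proof.* Composition with the parity operator converts anticommutation of odd maps into commutation. We may therefore use graded commutators in the definition of $\operatorname{Hom}_\triangle$.

Let $F$ and $\bar F$ be the complexes of triangular maps for the unbarred and barred differentials. Let $G=\bigoplus\operatorname{Hom}(E_i,E_i')$, with zero differential. The difference of diagonal parts gives an exact sequence
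$$0\to\hom_{\mathcal B}(E,E')\to F\oplus\bar F\to G\to0.\tag{2}$$
Let $S(E,E')\subset G$ consist of the triples commuting with $f_0,f_1,f_2$, and define $\bar S$ similarly. We claim that $H(F)\to G$ is injective with image $S$.

By the normalization above, $(E,D)$ is a sum of complexes $[pq]$, $p<q$, each consisting of an isomorphism from a line in $E_p$ to a line in $E_q$. For maps $[pq]\to[p'q']$, the complex $F$ has one generator for each pair $x\le y$ with $x\in\{p,q\}$ and $y\in\{p',q'\}$. Its homology is one-dimensional when the two complexes coincide, and in the cases
$$[12]\to[01],\qquad[02]\to[12],\qquad[01]\to[02].$$
In these cases the diagonal part of the generator spans $S$. In the three reversed cases, $H(F)$ and $S$ both vanish. This proves the claim.

Now (2) gives
$$0\to G/(S+\bar S)\to\operatorname{Hom}_{\mathcal B}(E,E')\to S\cap\bar S\to0.$$
If $\varphi\in S(E,E')$ and $\psi\in S(E',E)$, then $\psi\varphi$ is an endomorphism of the acyclic complex $(E,f_0+f_1+f_2)$, so its supertrace is zero. The list above also shows that $\dim S(E,E')+\dim S(E',E)=\dim G$. Hence $S(E',E)$ is the annihilator of $S(E,E')$, and likewise for $\bar S$. The dual of $G/(S+\bar S)$ is therefore $\operatorname{Hom}_\triangle(E',E)$. ∎

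The outer dimensions differ by $\dim S(E,E')-\dim S(E',E)=\sum(r_{i+1}r_i'-r_ir'_{i+1})$, where $r_i=\operatorname{rank}f_i$. Substituting $r_i=\frac12(h_0+h_1+h_2)-h_{i+2}$ gives (1).

### 2.2. Bands and curves

The arcs $a_{s_i}$ cut $T^\circ$ into two triangles, which the elliptic involution $\iota$ exchanges. A primitive curve with a local system, in minimal position with these arcs, defines a pair of triangles called a *band*. Each crossing with $a_{s_i}$ contributes its fibre to $E_i$. Parallel transport across the first triangle gives the $f_i$, and transport across the second gives the $\bar f_i$.

The relations $f_{i+1}f_i=\bar f_{i+1}\bar f_i=0$ define a string algebra. Its finite-dimensional modules are uniquely direct sums of string and band modules [CB]. A string fails to be exact at its ends. Thus every pair of triangles is a sum of bands and determines a multicurve, whose multiplicities are the ranks of the local systems. The same theorem for the double cover of the quiver gives a graded decomposition, in which parity alternates along each band.

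Rescaling any of the six maps leaves the multicurve unchanged. Exchanging $f$ and $\bar f$ applies $\iota$. The sum of the six maps is invertible on a peripheral band and nilpotent on any other, so there are no morphisms between these two kinds.

**Lemma 2.2.** *Let $E,E'$ be exact objects whose multicurves $\gamma,\gamma'$ have no peripheral component. Then $\dim\operatorname{Hom}_{\mathcal B}(E,E')\ge i(\gamma,\gamma')$, with equality if there is no common component.*

*Proof.* Consider two bands with fibres $V,V'$. By [Kr], $\operatorname{Hom}_\triangle(E,E')$ has one summand $\operatorname{Hom}(V,V')$ for each occurrence of a finite string as a quotient of the first band and a submodule of the second. If the curves coincide there is one further summand, consisting of the maps of local systems.

Such a string corresponds to a pair of lifts to the universal cover which cross the same finite sequence of arcs. The quotient and submodule conditions say that the first lift arrives on one side of the second and departs on the other. Exchanging the two sides exchanges the roles of $E$ and $E'$. Any two crossing lifts cross a common arc. Each crossing therefore occurs in exactly one of the outer terms of Proposition 2.1. ∎

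### 2.3. Twisting along a line

**Lemma 2.3.** *Let $L$ be a rank one band on the simple closed curve of slope $s_0$ or $s_2$. Then $\mathcal T_L$ changes the multicurve of every exact object $E$ by a Dehn twist along that curve. The direction of the twist is independent of $E$.*

*Proof.* Take the slope $s_2$, so that $L=(\mathbb C\rightrightarrows\mathbb C\rightrightarrows0)$. Forgetting $E_2$ gives an exact functor $r$ to the 2-periodic derived category of the Kronecker quiver, which is that of $\mathbb P^1$. The cones of $f_0$ and $\bar f_0$ are the derived fibres of $rE$ at $0$ and $\infty$, and $rL=\mathcal O_p$ with $p\neq0,\infty$. By exactness, the connecting maps identify both fibres with $E_2$. The pair of triangles is recovered from $rE$ and these two identifications.

Cutting along $a_{s_2}$ turns $T^\circ$ into an annulus. It cuts the multicurve into arcs and core circles, which are the summands of $rE$. Arcs running across the annulus are, up to shift, the line bundles $\mathcal O(n)$, where $n$ measures their winding. The other summands are torsion sheaves. The two identifications record how the ends of the arcs are joined.

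The kernel of the surjection $\hom(L,E)\to\hom(rL,rE)$ is $\hom((L,D),E_2)\oplus\hom((L,\bar D),E_2)$, which is acyclic. Hence
$$r\mathcal T_LE=\mathcal T_{\mathcal O_p}rE=rE\otimes\mathcal O(p).$$
This raises each winding by one and preserves each torsion summand. The map $E\to\mathcal T_LE$ is the identity on $E_2$, and on each summand it is an isomorphism near $0$ and $\infty$. So the ends are joined as before, up to non-zero scalars. This describes a Dehn twist.

For the slope $s_0$, forget $E_0$ instead. Then $\hom(L,E)=\hom(rL,rE)$, and the argument is the same. ∎

## 3. A category of three-manifolds

### 3.1. The input from gauge theory

Bundles have structure group $SO(3)$. A bundle is *odd* on a surface if $w_2$ is non-zero there, and *admissible* if it is odd on some oriented surface. For admissible $Y$, let $C(Y)$ be the Floer complex for the determinant-one gauge group. We reduce its relative grading modulo $4$, with the differential of degree $+1$. Let $I(Y)$ be the generalized $2$-eigenspace of $\mu(\mathrm{pt})$ on its homology. We use the following facts.

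**(I1)** [KM1, §7] The group $I(Y)$ vanishes if the bundle is odd on a sphere. It is one-dimensional for a torus bundle with odd fibre. The excision cobordism along odd tori induces an isomorphism. Genus one closures compute sutured instanton homology, and $I(Y\#T^3)\cong I^\#(Y)$ when the bundle on $T^3$ is non-trivial.

**(I2)** [KM2, §§3.9, 5; Sc, §§4–6] Consider a connected cobordism with admissible ends, and a generic family of perturbed metrics on it over a polytope $G$. The faces may be broken along admissible separating hypersurfaces. Counting instantons gives a map $m_G$ with $dm_G\pm m_Gd=m_{\partial G}$, and a broken face contributes the composite of the maps of its pieces. Generic families given compatibly on $\partial G$ extend over $G$.

**(I3)** [Sc, §§3, 5] Every bundle on a 2-handle cobordism $Y_0\to Y_1$ begins a surgery triad $Y_0\to Y_1\to Y_2$ of bundles. Suppose all three are admissible. The composite cobordism contains a three-sphere splitting off $\overline{\mathbb{CP}}{}^2$, and families broken along this sphere contribute zero. A path from a metric broken along $Y_1$ to one broken along the sphere therefore gives a null-homotopy of the composite map. The resulting complex on $C(Y_0)\oplus C(Y_1)\oplus C(Y_2)$ is acyclic.

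**(I4)** [Sc, §7, Corollary 1.4] The group $I^\#$ satisfies the Künneth formula. For any bundle on a rational homology sphere, its Euler characteristic has absolute value $|H_1|$. Also $I^\#(S^1\times S^2)\cong H^*(S^3)$, with the invariant of $S^1\times B^3$ in degree $0$.

### 3.2. The composition maps

Fix a torus $R$ with an odd bundle and put $\Sigma=T\#R$. We call the two summands the *left* and *right handles*, and extend the bundle trivially over the left one. An *object* is a compact connected oriented three-manifold $N$ with a bundle, whose boundary is identified, together with its bundle, with $F=\Sigma\sqcup-R$. Each $Y(N,N')=-N\cup_FN'$ is admissible.

Given objects $N_0,\dots,N_n$, take a disc $\mathbb D$ with disjoint boundary arcs $\epsilon_0,\dots,\epsilon_n$ in cyclic order, and form
$$W(N_0,\dots,N_n)=(\mathbb D\times F)\cup\bigsqcup_i(\epsilon_i\times N_i).$$
This is a cobordism from $\bigsqcup Y(N_{i-1},N_i)$ to $Y(N_0,N_n)$. A chord joining non-adjacent arcs $\epsilon_i,\epsilon_j$ gives a copy of $Y(N_i,N_j)$ which cuts $W$ into two cobordisms of the same kind. Systems of disjoint chords index the faces of the associahedron of dimension $n-2$.

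By induction on $n$, choose generic families over the associahedra which restrict on each face to the product of the families already chosen. By (I2), the resulting maps $m_n$ satisfy the $A_\infty$ relations.

We fix signs and degrees as follows. Choose a reference connection on each $Y(N,N')$. Then $W(N_0,\dots,N_n)$ has a determinant line $o(N_0,\dots,N_n)$, graded by the index modulo $4$, and gluing of these lines is associative. Fix an object $B$ and put $\ell(N,N')=o(B,N,N')$. Two ways of cutting $W(B,N_0,\dots,N_n)$ give
$$\textstyle\bigotimes_i\ell(N_{i-1},N_i)\cong\ell(N_0,N_n)\otimes o(N_0,\dots,N_n).$$
Set $\hom(N,N')=\ell(N,N')\otimes C(Y(N,N'))$. Then $m_n$ needs no further choice of orientation, has degree $2-n$, and obeys the Koszul sign rule.

The four-manifold $[0,1]\times N$ bounds $Y(N,N)$. Gluing it to $W(N',N,N)$ or $W(N,N,N')$ gives a product cobordism. Multiplication by its invariant is therefore bijective on both sides, which implies that $N$ has a cohomological unit.

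We pass to the split closure of the category of twisted complexes, and use a minimal strictly unital model [Se, Chapter I]. The cobordisms are connected, so $\mu(\mathrm{pt})$ acts centrally on cohomology. It splits each $N$ into mutually orthogonal generalized eigensummands. From now on $N$ denotes the summand for the eigenvalue $2$. Thus
$$\operatorname{Hom}(N,N')=I(Y(N,N')).$$

Let $c\subset\Sigma$ be a non-separating curve. A *compression body on $c$* is any object obtained from $\Sigma\times[0,1]$ by attaching a 2-handle along $c$.

**Lemma 3.1.** *Let $U,U'$ be compression bodies on $c,c'$. Then $\operatorname{Hom}(U,U')$ is one-dimensional if $c,c'$ meet once, and zero if they are disjoint and not homologous. Also $\operatorname{Hom}(U,U)\cong H^*(S^3)$.*

*Proof.* In the first case $Y(U,U')$ is a torus bundle. In the second, compressing $\Sigma$ along both curves gives an odd sphere. Finally $Y(U,U)=(S^1\times S^2)\#T^3$, with the bundle trivial on the first summand. Apply (I1) and (I4). ∎

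### 3.3. Triads and Dehn twists

**Lemma 3.2.** *Let $N_0\to N_1\to N_2$ be the surgery triad of a framed knot in an object. Up to shift, $N_2$ is the cone of the morphism defined by the first 2-handle cobordism.*

*Proof.* We argue before taking eigensummands. With corners straightened, the first cobordism is a four-manifold $V_{01}$ bounded by $Y(N_0,N_1)$. It defines a cycle $v_{01}\in\hom(N_0,N_1)$. Gluing $V_{01}$ to $W(N,N_0,N_1)$ gives the 2-handle cobordism $Y(N,N_0)\to Y(N,N_1)$, so $m_2(v_{01},\cdot)$ is a chain map for that cobordism. The same applies to the second cobordism $V_{12}$.

Gluing $V_{01}$ and $V_{12}$ to $W(N_0,N_1,N_2)$ gives their composite. A path from this broken metric to one broken along the three-sphere defines a chain $k$ with $dk=\pm m_2(v_{12},v_{01})$. So $(v_{01},v_{12},k)$ is a twisted complex $\Theta$.

In $\hom(N,\Theta)$, the component from the first term to the third is
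$$m_3(v_{12},v_{01},\cdot)\pm m_2(k,\cdot).$$
This is the map of two concatenated paths of metrics on the composite cobordism $Y(N,N_0)\to Y(N,N_2)$. The concatenation starts broken along $Y(N,N_1)$ and ends broken along the sphere.

The space of metrics is contractible, as is the space of metrics broken along a given hypersurface. Hence our path and the path of (I3) are two sides of a two-parameter family, whose other sides stay broken along $Y(N,N_1)$ and along the sphere. By (I2), this family gives a triangular isomorphism from $\hom(N,\Theta)$ to the acyclic complex of (I3). This holds for every $N$, including the $N_i$. So $\Theta\cong0$. ∎

Let $\tau_c$ be the Dehn twist of $\Sigma$ effected by $(-1)$-surgery on $c$ in a collar, relative to the surface framing. Its handedness will play no role.

**Lemma 3.3.** *Let $U$ be a compression body on $c$. Up to shift, $\mathcal T_UN$ is $N$ with its boundary identification composed with a lift of $\tau_c$ to the bundle. The lift is supported near $c$ and depends only on $U$.*

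*Proof.* The object $N_0=U\cup_R-U\cup_\Sigma N$ is the $0$-surgery on $c$ in the collar of $N$. Composition through $U$ is induced by attaching $U\times[-1,1]$ to the cylinder on $U\sqcup Y(U,N)$, along $U$ and $-U$. Since $U$ is $R\times[0,1]$ with a 1-handle, this attachment has two steps. Attaching $R\times[0,1]\times[-1,1]$ is an excision cobordism ending at $N_0$. What remains is the 2-handle cobordism $N_0\to N$.

Straightening corners as in Lemma 3.2, we find that evaluation factors, up to signs on homogeneous summands, as
$$\operatorname{Hom}(U,N)\otimes U\xrightarrow{\ j\ }N_0\xrightarrow{\ v\ }N.$$
For each $N'$, the map that $j$ induces on $\operatorname{Hom}(N',\cdot)$ is the excision map, again up to such signs. So $j$ is an isomorphism. By Lemma 3.2, the cone of $v$ is the $(-1)$-surgery on $c$. The whole triad takes place in a neighbourhood of $c$ in the collar and is independent of $N$. ∎

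### 3.4. Generation by triads

Call a class of three-manifolds with a fixed boundary *closed* if it contains the third member of a surgery triad whenever it contains two. The following kind of statement is known (compare [Cu, Ni]); we include a proof.

**Lemma 3.4.** *Let $\mathcal S$ be a closed class of compact connected oriented three-manifolds bounded by a connected surface $S$ of genus $g\geq1$.*

(a) *If $\mathcal S$ contains all handlebodies in which a given non-separating curve $c$ meets some meridian once, then it contains all handlebodies.*

(b) *If $\mathcal S$ contains all handlebodies, then it contains every such manifold.*

*Proof.* (a) Call a non-separating curve *good* if every handlebody in which it bounds a disc lies in $\mathcal S$. Curves meeting $c$ once are good. A curve $x$ disjoint from $c$ and not homologous to it is good, by induction on $g$ applied to $S$ compressed along $x$.

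Suppose good curves $x,y$ meet once, and $x$ bounds a disc in a handlebody $H$. Then $H$, $\tau_y^{\pm1}H$ and the $0$-surgery on $y$ form a triad. The last is a handlebody in which $y$ bounds a disc. So $\tau_y^{\pm1}x$ is good. In particular $c=\tau_x(\tau_cx)$ is good, where $x$ meets $c$ once.

Thus all curves of a Humphries generating system containing $c$ are good. If a mapping class $\phi$ takes this system to good curves, so does $\phi\tau_y^{\pm1}$ for each $y$ in the system. Hence every non-separating curve is good.

(b) Every manifold in question is a handlebody with $k$ two-handles attached successively along non-separating curves. We induct on $k$, for all $S$ at once. Let $c\subset S'$ be the last attaching curve. The manifolds bounded by $S'$ which lie in $\mathcal S$ after this attachment form a closed class. It contains all handlebodies by (a), so the induction hypothesis applies to it. ∎

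## 4. Gluing along the torus

### 4.1. Three curves that exchange the handles

Let $M$ be a marked manifold with a bundle trivialized over its boundary. The boundary connected sum $M^\sharp=M\natural(R\times[0,1])$ is an object, and
$$\operatorname{Hom}(M^\sharp,M'^\sharp)=I^\#(-M\cup_TM')$$
with the glued bundle. If $M$ is a solid torus, $M^\sharp$ is a compression body on its meridian.

Choose a chain of five curves $a,b,c,d,e$ in $\Sigma$, with $a,b$ in the left handle and $d,e$ in the right one. We will use the identity $\tau_x\tau_y(x)=y$ for curves meeting once. The map $\rho=\tau_a\tau_b\tau_e\tau_d$ cyclically permutes each of the triples
$$(s_2,s_1,s_0)=(a,b,\tau_ab),\qquad(r_2,r_1,r_0)=(e,d,\tau_ed).$$
We take the first triple as the slopes of the introduction. Put $c_i=\rho^{2-i}c$. Then $c_i$ is disjoint from $s_i,r_i$ and meets each other $s_j,r_j$ once. Conjugating $\rho$ by $\rho^2$ shows that $\rho=\tau_{s_0}\tau_{r_0}\tau_a\tau_e$. Therefore
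$$c_1=\tau_{s_0}\tau_{r_0}c_2,\qquad c_0=\tau_{s_2}\tau_{r_2}c_1.$$

Once and for all, choose compression bodies $C_2$ on $c_2$, $L_j$ on $s_j$ and $P_j$ on $r_j$. Set
$$C_1=\mathcal T_{L_0}\mathcal T_{P_0}C_2,\qquad C_0=\mathcal T_{L_2}\mathcal T_{P_2}C_1.$$
By Lemma 3.3, each $C_i$ is a compression body on $c_i$, up to shift.

Put $A_{ij}=\operatorname{Hom}(C_j,C_i)$ for $i<j$. For an object $X$, the spaces $E_i=\operatorname{Hom}(C_i,X)$ form an $A_\infty$ module over the directed algebra defined by the $A_{ij}$. The morphism complex between two such modules is
$$K(X,X')=\bigoplus_i\operatorname{Hom}(E_i,E_i')\oplus\bigoplus_{i<j}\operatorname{Hom}(E_i\otimes A_{ij},E_j')\oplus\operatorname{Hom}(E_0\otimes A_{01}\otimes A_{12},E_2').$$

**Proposition 4.1.** *For $X=M^\sharp$ and $X'=M'^\sharp$, the natural map $\hom(X,X')\to K(X,X')$ is a quasi-isomorphism.*

*Proof.* Expanding the three twists shows that the cone of this map is, up to shift, $\hom(\mathcal T_{C_2}\mathcal T_{C_1}\mathcal T_{C_0}X,X')$. By Lemma 3.3, the twisted object is $X$ reglued by a lift of
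$$\psi=\tau_{c_2}\tau_{c_1}\tau_{c_0}=\delta^3\rho^{-3},\qquad\text{where }\delta=\tau_c\rho.$$
We have $\delta(s_0)=a$, $\delta(r_0)=e$, $\delta(a)=\tau_cb$, and
$$\delta^2(a)=\tau_c\tau_e\tau_d\tau_a(\tau_b\tau_cb)=\tau_e(\tau_c\tau_dc)=\tau_ed=r_0.$$
So $\psi(s_0)=r_0$ and $\psi(a)=e$. Thus $\psi$ carries the left handle to the right handle.

The curve separating the handles consequently bounds a disc in $\psi X$ as well as in $X'$. The left handle, capped by the disc in $X'$, bounds $M'$. The right handle, capped by the disc in $\psi X$, bounds $M$. Hence the sphere formed by the two discs is homologous to $\Sigma$ modulo $2$. It is odd, so the cone is acyclic by (I1). ∎

### 4.2. The algebra of the three curves

**Lemma 4.2.** *Each $A_{ij}$ can be identified with $A=\mathbb C[t]/(t^2-1)$, where $\deg t=2$, so that composition $A_{01}\otimes A_{12}\to A_{02}$ is multiplication.*

*Proof.* The objects $L_0$ and $P_0$ are orthogonal. So $A_{12}$ is the homology of the cone of
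$$\bigoplus_{Q=L_0,P_0}\operatorname{Hom}(Q,C_2)\otimes\operatorname{Hom}(C_2,Q)\longrightarrow\operatorname{Hom}(C_2,C_2)=H^*(S^3).$$
Each summand is a line. Its image is non-zero, since $\operatorname{Hom}(C_2,\mathcal T_QC_2)$ is one-dimensional by Lemmas 3.1 and 3.3. The image does not contain the identity, since $C_2$ pairs non-trivially with both $L_0$ and $P_0$ and so is a summand of neither. Both lines therefore map onto $H^3$.

Thus $A_{12}$ has generators in degrees $0$ and $2$, the first being the natural map $v\colon C_2\to C_1$. The same holds for $A_{01}$ and the natural map $u\colon C_1\to C_0$. The cone of $v$ is orthogonal to $C_0$, and the cone of $u$ is orthogonal to $C_2$. Composition with $v$ and with $u$ therefore identifies $A_{01}$ and $A_{12}$ with $A_{02}$. The product becomes unital and graded, so it is that of $\mathbb C[t]/(t^2-\kappa)$. It remains to show that $\kappa\ne0$.

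For a solid torus $X$ with meridian $s_2$, the spaces $E_i$ have dimensions $(1,1,0)$. The module is given by a homogeneous functional $\alpha$ on $A_{01}$. By Proposition 4.1, $\alpha\neq0$, since $X$ has no non-trivial idempotent.

There are two such solid tori, distinguished by the relative $w_2$ of the meridian disc. They are orthogonal, because their union contains an odd sphere. Their functionals are therefore not proportional, and one of them satisfies $\alpha(t)=0$. Likewise, some solid torus $X'$ with meridian $s_0$ has dimensions $(0,1,1)$ and a non-zero functional $\beta$ on $A_{12}$ with $\beta(t)=0$.

For these choices $K(X,X')$ is
$$\mathbb C\to A_{01}^*\oplus A_{12}^*\oplus A_{02}^*\to(A_{01}\otimes A_{12})^*.$$
Its homology is one-dimensional by Proposition 4.1, so the second map is onto. Its image is spanned by $A_{01}^*\otimes\beta$, by $\alpha\otimes A_{12}^*$, and by the functionals factoring through the product. If $\kappa=0$, all of these vanish on $t\otimes t$, a contradiction. Rescaling $t$ gives $\kappa=1$. ∎

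Put $\varepsilon=(1+t)/2$ and $\bar\varepsilon=(1-t)/2$. Since $\varepsilon\bar\varepsilon=0$, there are $\mathbb Z/2$-graded twisted complexes
$$Z=[C_2\xrightarrow{\bar\varepsilon}C_1\xrightarrow{\varepsilon}C_0],\qquad\bar Z=[C_2\xrightarrow{\varepsilon}C_1\xrightarrow{\bar\varepsilon}C_0].$$
The complexes $\hom(Z,X)$ and $\hom(\bar Z,X)$ have the same underlying space and define an object $\Phi(X)$ of $\mathcal B$. The functor $\Phi$ preserves cones.

Evaluation on $\varepsilon,\bar\varepsilon$ in $A_{01}$ and $A_{12}$, and on $\varepsilon\otimes\bar\varepsilon$ and $\bar\varepsilon\otimes\varepsilon$, maps $K(X,X')$ onto $\hom_{\mathcal B}(\Phi X,\Phi X')$. These two tensors span the kernel of multiplication. The kernel of evaluation is therefore the cone of the identity of $\operatorname{Hom}(E_0\otimes A_{02},E'_2)$. So $\Phi$ induces an isomorphism
$$I^\#(-M\cup_TM')\cong\operatorname{Hom}_{\mathcal B}(\Phi M^\sharp,\Phi M'^\sharp).\tag{3}$$

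**Lemma 4.3.** *The object $\Phi M^\sharp$ is exact. Its multicurve has no peripheral component and is $\iota$-invariant.*

*Proof.* A non-zero homogeneous functional on $A$ vanishes on neither $\varepsilon$ nor $\bar\varepsilon$. So solid tori with meridian $s_0$ or $s_2$ give rank one bands on these curves.

Consider the marked $M$ such that, for every bundle, $M^\sharp$ lies in the triangulated category generated by these solid tori. By Lemma 3.2 they form a closed class. Moving through the Farey triangulation shows that it contains all solid tori. By Lemma 3.4 it contains every $M$. Exactness and orthogonality to peripheral bands both pass to cones, which proves the first two claims.

Let $J$ act on $\operatorname{Hom}(C_i,M^\sharp)$ by $(\sqrt{-1})^{\deg}$, using the $\mathbb Z/4$-grading. Since $\deg t=2$ and $m_n$ has degree $2-n$, conjugation by $J$ exchanges $f_0,f_1,\theta$ with $\bar f_0,\bar f_1,\bar\theta$, up to non-zero scalars. This proves $\iota$-invariance. ∎

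### 4.3. The splicing formula

*Proof of Theorem 1.1.* Give $M$ the product bundle and let $\mathbb H(M)$ be the pair of triangles of $\Phi M^\sharp$. By (3) and Proposition 2.1, it remains to show that $\operatorname{Hom}(C_i,M^\sharp)\cong KHI(M,s_i)$. We do so for every boundary trivialization of the trivial bundle.

The curve $c_i$ is a band sum of $s_i$ and $r_i$. So $Y(C_i,M^\sharp)$, cut along $R$, is $M$ glued to $R\times[0,1]$ along annular neighbourhoods of $s_i$ and $r_i$. Equivalently, it is $M$ with a thickened annulus attached along two sutures of slope $s_i$. Thus $Y(C_i,M^\sharp)$ is a genus one closure of the sutured manifold defining $KHI(M,s_i)$.

The first homology of the part of the cut manifold outside $M$ is generated by its two copies of $R$. Our bundle therefore differs from the standard bundle on the closure by the dual of a curve in $R$. Excision with a three-torus carrying that curve removes the difference, by (I1). ∎

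*Proof of Theorem 1.2.* Let $\gamma(M)$ be the multicurve of $\mathbb H(M)$. Let $L$ be a solid torus with meridian $s\in\{s_0,s_2\}$. By (3), $\Phi\mathcal T_LM^\sharp\cong\mathcal T_{\Phi L}\Phi M^\sharp$. By Lemmas 3.3 and 2.3, changing the marking by the corresponding lift of $\tau_s$ changes the multicurve by $\tau_s^{\pm1}$, with a sign independent of $M$.

A solid torus with meridian $s_i$ has the curve $s_i$, as its dimension vector shows. Since $\tau_{s_0}s_2=s_1$ and $\tau_{s_2}s_1=s_0$, the sign is positive.

The two solid tori with meridian $s_0$ give different lifts of $\tau_{s_0}$. Indeed, in the notation of Lemma 4.2, they twist a solid torus with meridian $s_2$ into bands with
$$\theta/\bar\theta=\frac{\alpha(\varepsilon)\beta(\bar\varepsilon)}{\alpha(\bar\varepsilon)\beta(\varepsilon)},$$
and this ratio has opposite signs for the two choices of $\beta$. These two lifts and one lift of $\tau_{s_2}$ generate the group $H^1(T;\mathbb Z/2)\rtimes SL_2(\mathbb Z)$ of all changes of marking and trivialization. Hence $\gamma(M)$, regarded in $\partial M$, is independent of both.

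Any slope is $s_0$ for some marking, which gives the formula for $\dim KHI(M,s)$. The remaining statements follow from (3) and Lemmas 2.2 and 4.3. ∎

In particular, a solid torus with either bundle has its meridian as its multicurve.

## 5. Toroidal rational homology spheres

### 5.1. Pulling the curves tight

Following [HRW, §7], we represent curves by geodesics for the flat metric. Their lifts lie in the completion of the universal cover of $T^\circ$, which is a CAT(0) space. A simple component is a *line* missing the puncture. Any other non-peripheral component is a cyclic sequence of *segments*, each a copy of some $a_s$, joined at *corners*.

A corner is recorded by the interval $I$ of directions that it sweeps out as seen from the puncture. This interval is defined modulo $2\pi$, and $|I|\ge\pi$. Its two ends have the slopes of the adjacent segments. The corner is *flat* if $|I|=\pi$, and *sharp* otherwise. A non-simple component without sharp corners is called *straight*. It passes the puncture on both sides, so it has at least two segments.

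Lines and segments, counted with multiplicity, are called *pieces*. The intersection number of $\gamma$ with a line of slope $s$ is
$$\|s\|=\sum_{\text{pieces }\sigma}|s\cdot\sigma|.$$

Now let $\gamma,\gamma'$ be $\iota$-invariant. The involution sends $I$ to $I+\pi$, so sharp corners come in pairs. Two lifts meet in a convex set, so each crossing is of exactly one of three kinds.

* A *transverse crossing* occurs away from the puncture. Non-parallel pieces $\sigma,\sigma'$ give $|\sigma\cdot\sigma'|$ of these, or one fewer if both are segments.
* A *link* consists of two corners, each containing exactly one end of the other in its interior.
* An *overlap* is a crossing along common segments.

By symmetry, the number of links is $\frac12\sum_{I,J}\ell(I,J)$. Here $I,J$ run over the corners of $\gamma,\gamma'$, and $\ell(I,J)$ counts the integers $k$ for which $I$ and $J+k\pi$ link. If $|I|\le|J|$, then $\ell(I,J)$ counts the translates by $\pi\mathbb Z$ of the two ends of $J$ that lie in the interior of $I$. Consequently:

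* if $I$ is flat of slope $s$, then $\ell(I,J)$ is the number of ends of $J$ whose slope is not $s$;
* if $I$ and $J$ are sharp, then $\ell(I,J)\ge2$.

### 5.2. Incompressible boundary

Let $M$ be irreducible with incompressible torus boundary and $b_1(M)=1$. Let $\lambda$ be its rational longitude, of order $p$ in $H_1(M)$. Put $h(s)=\dim KHI(M,s)$.

**Lemma 5.1.** (a) *The functions $h$ and $\|\cdot\|$ do not agree on any neighbourhood of $\lambda$ in the space of slopes. Consequently $\gamma(M)$ has a sharp corner or a straight component of slope $\lambda$.*

(b) *If all pieces of $\gamma(M)$ have the same slope, then this slope is $\lambda$ and there are at least three pieces.*

*Proof.* (a) Suppose $\lambda,\mu,\mu'$ have pairwise distance one. After possibly exchanging $\mu$ and $\mu'$, the graded bypass triangles [LY1, Lemma 2.6] are exact triangles
$$KHI(M,\lambda;\,j\pm p/2)\to KHI(M,\mu';\,j)\to KHI(M,\mu;\,j)\to KHI(M,\lambda;\,j\pm p/2),$$
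one for each sign and each Alexander grading $j$.

If $|h(\mu)-h(\mu')|=h(\lambda)$, the middle maps are injective or surjective. The summands of $KHI(M,\lambda)$ in gradings $j+p/2$ and $j-p/2$ then have equal dimension for every $j$. This forces $KHI(M,\lambda)=0$, contradicting the non-vanishing theorem for taut sutured manifolds [KM1, Theorem 7.12].

On the other hand, $\|\mu+(n+1)\lambda\|=\|\mu+n\lambda\|+\|\lambda\|$ for large $n$. This proves the first statement. If there is no sharp corner, then $h(s)=\|s\|$ unless $s$ is the slope of a straight component. This proves the second.

(b) For every $s$ other than the common slope, Theorem 1.2 and (I4) give
$$\|s\|=\dim I^\#(M(s))\ge p\,|\operatorname{Tors}H_1(M)|\,|s\cdot\lambda|.$$
So the common slope is $\lambda$. By (a) there are at least two segments. Suppose there are exactly two pieces. Since $p$ divides $|\operatorname{Tors}H_1(M)|$, the inequality gives $p=1$.

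The multicurve now has no line, and it misses the line of slope $\lambda$. By (3) and Lemma 2.2, $I^\#(M(\lambda))$ vanishes both for the trivial bundle and for the bundle dual to the core of the filling. The latter is admissible because $p=1$.

Write $M(\lambda)=Y_1\#Y_2$, with $Y_1$ prime and $Y_2$ a rational homology sphere. If $Y_1=S^1\times S^2$, the trivial bundle has non-zero $I^\#$ by (I4). Otherwise $Y_1$ is irreducible. Its admissible bundles then have non-zero instanton homology [KM1, Theorem 7.21], and hence non-zero $I^\#$ [Sc, Theorem 1.3]. By (I4), this contradicts the vanishing for the second bundle. ∎

### 5.3. Counting crossings

*Proof of the inequality in Theorem 1.3.* By (I4) we may pass to a prime summand containing an incompressible torus. Then $Y=-M\cup_TM'$, where Lemma 5.1 applies to both sides and $\lambda\neq\lambda'$. Write $\gamma,\gamma'$ for the multicurves and $\|\cdot\|'$ for the intersection function of $\gamma'$. Suppose that $\dim I^\#(Y)\le4$, so that $i(\gamma,\gamma')\le4$.

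*Case 1: one multicurve, say $\gamma$, has no sharp corner.* By Lemma 5.1, $\gamma$ has a straight component $\eta$ of slope $\lambda$, and at least three pieces. By Section 5.1, transverse crossings and links together number $\sum_\sigma\|\sigma\|'$, summed over the pieces of $\gamma$.

If all pieces of $\gamma'$ have one slope, then $\|\lambda\|'\ge3$, and $\eta$ alone gives at least six crossings. So $\gamma'$ has pieces of two slopes, and $\|s\|'\ge1$ for every $s$. We have then found at least $2\|\lambda\|'+1$ crossings. Hence $\|\lambda\|'=1$, and exactly one piece of $\gamma'$ is not parallel to $\lambda$.

By Lemma 5.1(a), $\gamma'$ has a sharp corner, and therefore two. At most two of their four ends belong to the exceptional piece. So $\gamma'$ contains a run $\beta$ of segments of slope $\lambda$ that begins and ends at sharp corners.

Cutting $T^\circ$ along a line of slope $\lambda$ gives a pair of pants. The non-simple curve $\eta$ fills it, and $\beta$ is an essential arc in it from the puncture to itself. So $\eta$ crosses $\beta$ essentially. By planarity it does so an even number of times.

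At a sharp corner, a lift of $\gamma'$ leaves any lift of $\eta$ running along it on the side of the puncture. Each lift of $\eta$ crossing a lift of $\beta$ therefore crosses the corresponding lift of $\gamma'$ in an overlap. These overlaps are distinct, since none extends through a sharp corner. This gives at least $3+2$ crossings, a contradiction.

*Case 2: both multicurves have sharp corners.* If they have $2k$ and $2k'$ of them, these give at least $4kk'$ links. So $k=k'=1$, every pair of sharp corners has $\ell=2$, and there are no other crossings.

Suppose $\gamma$ has a line or a flat corner, of slope $s$. To avoid another crossing, all pieces of $\gamma'$ must have slope $s$. By Lemma 5.1(b), $\gamma'$ has at least three pieces, so it too has a line or a flat corner. Then all pieces of $\gamma$ have slope $s$. This gives $\lambda=s=\lambda'$, which is false. The same argument applies with $\gamma$ and $\gamma'$ exchanged.

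So each multicurve consists of two segments and two sharp corners. The two segments have different slopes by Lemma 5.1(b). Since $\iota$ exchanges the corners and preserves each segment, each multicurve is a single curve.

Suppose that the curves share a slope. Take lifts through a common segment. Both are reversed by the half-turn about its midpoint, so they cross or coincide. A crossing would be a fifth one, so $\gamma=\gamma'$. Let $x_i$ be the Euler characteristics of the three summands of $\Phi M^\sharp$. Those of $\Phi M'^\sharp$ are the same up to a common sign. By (3) and exactness,
$$\pm\chi(I^\#(Y))=\sum_i x_i^2+2\sum_{i<j}x_ix_j=(x_0+x_1+x_2)^2=0.$$
This contradicts (I4).

The four slopes are therefore distinct. There are no transverse crossings, so each slope of $\gamma$ is at distance one from each slope of $\gamma'$. Edges of the Farey triangulation do not cross, so the two pairs of slopes alternate around $\mathbb{RP}^1$.

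Let $I=[x,y]$ be the shortest of the four corners, and let $J$ be a corner of the other curve. By alternation, $(x,y-\pi)$ contains a translate of an end of $J$. That end then has two translates in the interior of $I$, and the other end has at least one. So $\ell(I,J)\ge3$, the final contradiction. ∎

## 6. The trefoil complements

Let $M$ be the exterior of the right-handed trefoil. By [BS2], $\dim I^\#(M(p/q))=|q|+|p-q|$. So $\gamma(M)$ has two pieces, of slopes $\infty$ and $1$. By Lemma 5.1(a), they are segments joined at two sharp corners $I$ and $I+\pi$.

Since $h(\infty)=3$, we have $|I|<2\pi$: otherwise each corner would cross $a_\infty$ at least twice. At a corner, the tangent line therefore turns through one of the two intervals of slopes bounded by $1$ and $\infty$. Outside that interval $h=\|\cdot\|$. By Lemma 5.1(a), it is the interval containing $0$. This determines $\gamma(M)$, and it is the trefoil curve of [HRW]. The left-handed trefoil is treated in the same way.

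**Corollary 6.1.** *If a rational homology sphere $Y$ is a union of two trefoil exteriors, then $\dim_{\mathbb C}I^\#(Y)=\dim_{\mathbb F_2}\widehat{HF}(Y)$.*

*Proof.* The two curves are different, by the Euler characteristic computation in Section 5.3. Both dimensions therefore equal their intersection number, by Theorem 1.2 and the pairing theorem of [HRW]. ∎

This answers the question about trefoil splices raised after [BS1, Conjecture 1.4].

*Proof of sharpness in Theorem 1.3.* Keep $M$ as above. Mark a second trefoil exterior $M'$ so that its segments have slopes $0$ and $1$ and its longitude has slope $1/2$. The two longitudes are at distance one, so $-M\cup_TM'$ is a toroidal integer homology sphere.

There are no transverse crossings. The corners of $\gamma(M')$ are the shorter ones. They turn through the slopes in $(0,1)$, which include no slope of $\gamma(M)$, so there are exactly four links. The common segment of slope $1$ gives one overlap. Hence $\dim I^\#(-M\cup_TM')=5$. ∎
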